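\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\begin{frontmatter}

\title{Nilpotent groups in which every abelian subgroup has rank at most $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest torsion-free rank of a finitely generated nilpotent group whose abelian subgroups have torsion-free rank at most $n$ is $n^2/4+O(n\log^2n)$. This determines the asymptotic behaviour of a function introduced by Wilson. We also solve the corresponding problem for complex Lie algebras, and prove that a group of order $p^N$ has an abelian normal subgroup of order at least $p^{(2-o(1))\sqrt N}$, improving the classical constant $\sqrt2$.
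\end{abstract}

\begin{keyword}
nilpotent group\sep abelian subgroup\sep self-centralizing subgroup\sep torsion-free rank
\end{keyword}

\end{frontmatter}

\section{Introduction}
\label{s:intro}

The {\it torsion-free rank} $h(G)$ of a finitely generated nilpotent group $G$ is the number of infinite factors in a series of $G$ with cyclic factors. Let $f(n)$ be the largest value of $h(G)$ when all abelian subgroups of $G$ have torsion-free rank at most $n$. Maximal abelian normal subgroups of nilpotent groups are self-centralizing, and this leads to the well-known bound $f(n)\le n(n+1)/2$. In 1982, Wilson \cite[Problem 8.76]{Kou} asked for the behaviour of $f(n)$ for large $n$, and in particular whether it has a quadratic lower bound.

Milenteva \cite{Mil04} answered the latter question with a lower bound whose leading term is $n^2/8$. This gives the order of growth of $f$, but leaves a factor of four between the bounds. The same gap occurs in two related problems. The largest dimension $l(n)$ of a finite-dimensional complex Lie algebra whose abelian subalgebras have dimension at most $n$ lies between $n^2/8+O(n)$ and $n(n+17)/2$, see \cite{Mil06}; the exact answer is known for algebras of class two \cite{BGH87,MilA}. A group of order $p^N$ has an abelian normal subgroup of order $p^k$ with $k(k+1)/2\ge N$, by an argument going back to Burnside and Miller, see \cite{Bur12} and \cite[III.7.3]{Hup67}. This gives roughly $k\ge\sqrt{2N}$, whereas Ol'shanskii \cite{Ols78} constructed groups whose abelian subgroups have order at most $p^{(1+o(1))\sqrt{8N}}$. To our knowledge, none of these leading constants has been improved.

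Here we close the gap for $f$ and for $l$, and narrow it for finite $p$-groups. Our plan resembles that of Delizia, Dietrich, Moravec and Nicotera \cite[Theorem 3.1]{DDMN16}, who proved that a non-abelian nilpotent group is finite if all its non-abelian subgroups are self-centralizing. In class two they bound the size of the group by counting the conjugates of the generators of a self-centralizing subgroup; in higher class they descend to a normal subgroup of smaller class. In our setting the first step gives the known estimate $n^2/4+n$. The descent needs a new argument, because we have to reach class two while losing only $o(n^2)$ of the rank.

The paper is arranged in the following way. Section~\ref{s:basic} contains the counting argument and some commutator calculus. In Section~\ref{s:classtwo} we carry out the descent, for finite $p$-groups and nilpotent Lie algebras at the same time. In Section~\ref{s:nilpotent} we construct matching examples from dihedral number fields and obtain our main result, Theorem~\ref{t:wilson}, which gives
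\[f(n)=\tfrac14n^2+O(n\log^2n).\]
Thus neither of the previous bounds has the correct leading term. In Section~\ref{s:lie} we show that, in contrast, $l(n)=\frac18n^2+O(n\log^2n)$. In Section~\ref{s:finite} we prove that every group of order $p^N$ has an abelian normal subgroup of order $p^k$ with $k\ge2\sqrt N-O(\log^2N)$, uniformly in $p$; we do not know whether the constant $2$ is best possible. We also answer two questions of Halasi, Podoski, Pyber and Szab\'o \cite{HPPS23} which compare abelian subgroups with abelian normal subgroups.

\section{Basic properties}
\label{s:basic}

Throughout Sections~\ref{s:basic} and~\ref{s:classtwo}, $G$ is either a finite $p$-group or a finite-dimensional nilpotent Lie algebra over an arbitrary field. We use the language of groups. For a Lie algebra, ``subgroup'' means subalgebra, ``normal subgroup'' means ideal, $XY$ means $X+Y$, and $1$ means $0$. {\it Normal} always means normal in $G$.

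For $X\le G$ put $\ell(X)=\log_p|X|$ or $\ell(X)=\dim X$, respectively, and for $Y\le X$ put $\ell(X:Y)=\ell(X)-\ell(Y)$. In these two sections $k$ is a positive integer such that
\begin{equation}
\label{e:hyp}
\ell(A)\le k\quad\text{for every abelian normal subgroup $A$ of $G$.}
\end{equation}

Commutators are left-normed. We write $[X,{}_0Y]=X$ and $[X,{}_{j+1}Y]=[[X,{}_jY],Y]$, so that $\gamma_j(Y)=[Y,{}_{j-1}Y]$. If $X,Y,Z$ are normal, then the three-subgroup lemma, or the Jacobi identity, gives
\begin{equation}
\label{e:three}
[X,Y,Z]\le[X,[Y,Z]]\,[X,Z,Y],\qquad [X,[Y,Z]]\le[X,Y,Z]\,[X,Z,Y].
\end{equation}
The second inclusion and induction on $j$ yield
\begin{equation}
\label{e:gamma}
[X,\gamma_j(Y)]\le[X,{}_jY]\qquad(j\ge1).
\end{equation}
For normal subgroups $X,Y,M$ we define
\[C_X(Y;M)=\{x\in X\mid [x,y]\in M\text{ for all }y\in Y\}.\]
This is the intersection of $X$ with the preimage of $C_{G/M}(YM/M)$, so it is normal. Recall that every non-trivial normal subgroup $P$ contains a normal subgroup $M$ with $\ell(P:M)=1$, and that any such factor $P/M$ is central in $G/M$.

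\begin{lemma}
\label{l:pairing}
Let $X,Y,M,P$ be normal subgroups with $M\le P$, $\ell(P:M)=1$ and $[X,Y]\le P$. Then $\ell(X:C_X(Y;M))=\ell(Y:C_Y(X;M))$.
\end{lemma}
\begin{proof}
Since $P/M$ is central in $G/M$, the commutator map $X\times Y\to P/M$ is a homomorphism in each variable. Its kernels are $C_X(Y;M)$ and $C_Y(X;M)$. The quotients by these kernels are vector spaces, over $\F_p$ in the group case, with a non-degenerate pairing. Hence they have the same dimension.
\end{proof}

The next lemma is the counting argument used in \cite[Theorem 3.1]{DDMN16}, applied to an abelian self-centralizing subgroup. The lemma and its two corollaries are well known.

\begin{lemma}
\label{l:count}
Let $K$ be normal, and let $A$ be maximal among the abelian normal subgroups of $G$ contained in $K$. Then $C_K(A)=A$. Suppose that $A$ is generated by $Z(K)$ and $x_1,\dots,x_s$, and that $Y_1,\dots,Y_s$ are subgroups with $[x_j,g]\in Y_j$ for all $g\in K$. Then $\ell(K:A)\le\ell(Y_1)+\dots+\ell(Y_s)$.
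\end{lemma}
\begin{proof}
If $C_K(A)>A$, then the normal subgroup $C_K(A)/A$ of $G/A$ contains a non-trivial central element $xA$, and $\langle x\rangle A$ contradicts the maximality of $A$. Thus $A=C_K(A)=\bigcap_jC_K(x_j)$. Counting the conjugates of $x_j$ in $K$, or taking the rank of $\mathrm{ad}\,x_j$ on $K$, we get $\ell(K:C_K(x_j))\le\ell(Y_j)$.
\end{proof}

\begin{corollary}
\label{c:classical}
We have $\ell(G)\le k(k+1)/2$, and $\gamma_k(G)$ is abelian.
\end{corollary}
\begin{proof}
Let $A$ be a maximal abelian normal subgroup, and let $a=\ell(A)\le k$. Choose normal subgroups $1=A_0<\dots<A_a=A$, so that $[A_j,G]\le A_{j-1}$. Lemma~\ref{l:count}, with $x_j\in A_j\setminus A_{j-1}$ and $Y_j=A_{j-1}$, gives $\ell(G)\le a+a(a-1)/2$. Moreover, $[A,\gamma_k(G)]\le[A,{}_kG]=1$, hence $\gamma_k(G)\le C_G(A)=A$.
\end{proof}

\begin{corollary}
\label{c:classtwo}
If $K$ is normal of class at most two, then $\ell(K)\le k^2/4+k$.
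\end{corollary}
\begin{proof}
Choose $A$ as in Lemma~\ref{l:count}, and put $a=\ell(A)$ and $z=\ell(Z(K))$. Then $A$ is generated by $Z(K)$ and $a-z$ further elements, and we may take each $Y_j=Z(K)$. Hence $\ell(K)\le a+z(a-z)\le k+k^2/4$.
\end{proof}

\section{Normal subgroups of class two}
\label{s:classtwo}

We now show that $G$ has a normal subgroup of class at most two and of small index. In the following proposition, the loss in $T$ is bounded by the amount by which $\gamma_i(C)$ decreases. The argument is in the spirit of Thompson's theorem \cite{Tho69} that a finite $p$-group whose abelianization is larger than that of every proper subgroup has class at most two. A similar induction is used for commutative matrix algebras in \cite[Theorem 1.13]{HPPS23}.

\begin{proposition}
\label{p:descent}
Let $i\ge2$, and let $C,T,N$ be normal subgroups such that $[T,{}_{i-1}C]\le N$. Then there exist normal subgroups $D\le C$ and $S\le T$ with
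\[\ell(C:D)\le\ell(N),\qquad \ell(T:S)\le\ell(\gamma_i(C):\gamma_i(D)),\qquad [S,{}_iD]=1.\]
\end{proposition}
\begin{proof}
We use induction on $\ell(N)$. Put $P=[N,C]$. If $P=1$, then we take $D=C$ and $S=T$. Otherwise choose a normal subgroup $M\le P$ with $\ell(P:M)=1$, and define the normal subgroups
\[C_0=C_C(N;M),\qquad N_0=C_N(C;M),\qquad T_0=C_T(\gamma_i(C);M).\]
Since $[N,C]\not\le M$, Lemma~\ref{l:pairing} gives
\begin{equation}
\label{e:costC}
\ell(C:C_0)=\ell(N:N_0)\ge1.
\end{equation}
By \eqref{e:gamma} we have
\[[T,\gamma_i(C)]\le[T,{}_iC]\le P,\qquad [T,\gamma_i(C_0)]\le[T,{}_iC_0]\le[N,C_0]\le M.\]
The first inclusion allows us to apply Lemma~\ref{l:pairing} to $T$ and $\gamma_i(C)$, and the second says that $\gamma_i(C_0)\le C_{\gamma_i(C)}(T;M)$. Therefore
\begin{equation}
\label{e:costT}
\ell(T:T_0)\le\ell(\gamma_i(C):\gamma_i(C_0)).
\end{equation}

Put $X_j=[T_0,{}_jC_0]$. We claim that
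\[[X_j,\gamma_{i-j}(C)]\le M\qquad(0\le j\le i-1).\]
For $j=0$ this is the definition of $T_0$. Suppose it holds for some $j\le i-2$, and write $Y=\gamma_{i-j-1}(C)$. By \eqref{e:gamma},
\[[X_j,Y]\le[X_j,{}_{i-j-1}C]\le[T,{}_{i-1}C]\le N.\]
Now \eqref{e:three} yields
\begin{align*}
[X_{j+1},Y]=[X_j,C_0,Y]&\le[X_j,[C_0,Y]]\,[X_j,Y,C_0]\\
&\le[X_j,\gamma_{i-j}(C)]\,[N,C_0]\le M,
\end{align*}
which proves the claim.

Taking $j=i-1$ we get $[X_{i-1},C]\le M$. As $X_{i-1}\le N$, this means that $[T_0,{}_{i-1}C_0]\le N_0$. By \eqref{e:costC}, the induction hypothesis applies to $C_0,T_0,N_0$. It provides normal subgroups $D\le C_0$ and $S\le T_0$ with $[S,{}_iD]=1$ and
\[\ell(C_0:D)\le\ell(N_0),\qquad \ell(T_0:S)\le\ell(\gamma_i(C_0):\gamma_i(D)).\]
Adding these inequalities to \eqref{e:costC} and \eqref{e:costT}, respectively, gives the result.
\end{proof}

\begin{corollary}
\label{c:derived}
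Every normal subgroup $C$ contains a normal subgroup $K$ of class at most two with $\ell(C:K)\le2\,\ell(C')$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{p:descent} with $i=2$, $T=C$ and $N=C'$. Both $\ell(C:D)$ and $\ell(C:S)$ are at most $\ell(C')$, and $K=D\cap S$ satisfies $[K,K,K]\le[S,D,D]=1$.
\end{proof}

The last two results do not use \eqref{e:hyp}. That hypothesis allows us to halve the excess of $\ell(\gamma_i(C))$ over $k$.

\begin{lemma}
\label{l:halving}
Let $C$ be normal and $i\ge2$. There exists a normal subgroup $D\le C$ such that
\[\ell(C:D)\le\ell(\gamma_{2i-1}(C))\quad\text{and}\quad \ell(\gamma_i(D))-k\le\tfrac12\bigl(\ell(\gamma_i(C))-k\bigr).\]
\end{lemma}
\begin{proof}
Apply Proposition~\ref{p:descent} with $T=\gamma_i(C)$ and $N=[T,{}_{i-1}C]=\gamma_{2i-1}(C)$. By \eqref{e:gamma} we have $[S,\gamma_i(D)]\le[S,{}_iD]=1$, so $S\cap\gamma_i(D)$ is an abelian normal subgroup. Since $S$ and $\gamma_i(D)$ both lie in $T$, it follows that
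\[\ell(\gamma_i(D))\le\ell(S\cap\gamma_i(D))+\ell(T:S)\le k+\ell(\gamma_i(C))-\ell(\gamma_i(D)).\]
This is equivalent to the second inequality.
\end{proof}

For the rest of the paper we write
\[e(k)=2k\bigl(\lceil\log_2k\rceil^2+2\bigr).\]

\begin{theorem}
\label{t:structure}
Let $G$ be a finite $p$-group or a finite-dimensional nilpotent Lie algebra satisfying \eqref{e:hyp}. Then $G$ has a normal subgroup $K$ of class at most two with $\ell(G:K)\le e(k)$. In particular,
\[\ell(G)\le k^2/4+k+e(k).\]
\end{theorem}
\begin{proof}
Put $t=\lceil\log_2k\rceil$ and $i_j=2^j+1$, so that $i_0=2$ and $i_{j+1}=2i_j-1$. We construct normal subgroups $G=G_t\ge G_{t-1}\ge\dots\ge G_0$ with
\[\ell(\gamma_{i_j}(G_j))\le2k\quad(0\le j\le t),\qquad \ell(G_{j+1}:G_j)\le2kt\quad(0\le j<t).\]
As $i_t>k$, the subgroup $\gamma_{i_t}(G)$ is abelian by Corollary~\ref{c:classical}, so $G_t=G$ has the required property.

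Suppose that $G_{j+1}$ has been constructed, and let $i=i_j$. Starting from $G_{j+1}$, apply Lemma~\ref{l:halving} $t$ times in succession, and call the resulting subgroup $G_j$. Every subgroup $C$ occurring in this process satisfies $\gamma_{2i-1}(C)\le\gamma_{i_{j+1}}(G_{j+1})$. Hence each application lowers $\ell(C)$ by at most $2k$, and $\ell(G_{j+1}:G_j)\le2kt$. Since $\ell(G)\le k^2$ by Corollary~\ref{c:classical}, we also have
\[\ell(\gamma_i(G_j))-k\le2^{-t}\bigl(\ell(\gamma_i(G_{j+1}))-k\bigr)\le2^{-t}k^2\le k.\]
This completes the construction.

Now $\ell(G:G_0)\le2kt^2$ and $\ell(G_0')\le2k$. By Corollary~\ref{c:derived} there is a normal subgroup $K\le G_0$ of class at most two with $\ell(G_0:K)\le4k$. Thus $\ell(G:K)\le e(k)$, and the last assertion follows from Corollary~\ref{c:classtwo}.
\end{proof}

\section{Infinite nilpotent groups}
\label{s:nilpotent}

A subspace is {\it isotropic} for an alternating bilinear map if the map vanishes on all pairs of its elements. The examples in \cite{Ols78,Mil04} come from maps $U\times U\to W$ in general position, for which isotropic subspaces are shown to have dimension at most about $2\dim U/\dim W$. We construct maps over $\Q$ for which the factor $2$ disappears.

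The starting point is the familiar fact that a real subspace on which a definite Hermitian form is real-valued contains no complex line. We apply it to two complex conjugations of one number field. Our maps are sums of expressions of the type $x\sigma(y)-y\sigma(x)$, which occur as commutators in Higman's Suzuki $2$-groups \cite{Hig63}. Examples in small dimension showing that isotropic subspaces depend on the ground field are given in \cite{BGH87,MilB}.

\begin{lemma}
\label{l:field}
Let $r\ge3$ be odd. There is a Galois extension $F/\Q$ whose group is dihedral of order $2r$, such that $\sum_jx_j\rho(x_j)\ne0$ for every involution $\rho\in\Gal(F/\Q)$ and all $x_1,\dots,x_m\in F$ which are not all zero.
\end{lemma}
\begin{proof}
The field $E=\Q(\sqrt{-2})$ has class number one and unit group $\{\pm1\}$. By Dirichlet's theorem there is a prime $q\equiv1\pmod{8r}$, and $q$ splits in $E$. By \cite[\S7.D]{Cox89}, the class group of the order of conductor $q$ in $E$ is isomorphic to $(\OO_E/q\OO_E)^\times/(\Z/q\Z)^\times$, so it is cyclic of order $q-1$. The corresponding ring class field $H\subseteq\CC$ is Galois over $\Q$, the group $\Gal(H/E)$ is isomorphic to this class group, and complex conjugation acts on it by inversion, see \cite[\S9.A and Lemma 9.3]{Cox89}.

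Let $F$ be the subfield of $H$ of degree $r$ over $E$. Then $F/\Q$ is Galois with dihedral group of order $2r$, and complex conjugation restricts to an involution $c$ of $F$. Since $r$ is odd, every involution has the form $\rho=g^{-1}cg$ with $g\in\Gal(F/\Q)$. Hence
\[g\Bigl(\sum\nolimits_jx_j\rho(x_j)\Bigr)=\sum\nolimits_j|g(x_j)|^2>0.\qedhere\]
\end{proof}

\begin{proposition}
\label{p:forms}
Let $m\ge1$, and let $w=2r$ with $r\ge3$ odd. There is an alternating bilinear map $b\colon\Q^{mw}\times\Q^{mw}\to\Q^w$ whose isotropic subspaces all have dimension at most $m$.
\end{proposition}
\begin{proof}
Let $F$ be as in Lemma~\ref{l:field}, and let $\sigma,\tau$ be involutions generating $\Gal(F/\Q)$. The space $U=F^m$ has dimension $mw$ over $\Q$. For $\rho\in\{\sigma,\tau\}$ and $x,y\in U$ put
\[h_\rho(x,y)=\sum_{j=1}^mx_j\rho(y_j),\qquad b_\rho(x,y)=h_\rho(x,y)-h_\rho(y,x).\]
The form $h_\rho$ is $F$-linear in the first variable and $\rho$-semilinear in the second, and $h_\rho(x,x)\ne0$ for $x\ne0$. Since $\rho(h_\rho(x,y))=h_\rho(y,x)$, the values of $b_\rho$ lie in $W_\rho=\{u\in F\mid\rho(u)=-u\}$, which has dimension $r$ over $\Q$. Thus $b=(b_\sigma,b_\tau)$ is an alternating $\Q$-bilinear map with values in $W_\sigma\times W_\tau\cong\Q^w$.

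Let $v_1,\dots,v_s$ be a $\Q$-basis of an isotropic subspace, so that $h_\rho(v_i,v_j)=h_\rho(v_j,v_i)$ for all $i,j$ and both choices of $\rho$. Consider the $F$-space of relations
\[R=\Bigl\{\lambda\in F^s\Bigm|\sum\nolimits_j\lambda_jv_j=0\Bigr\}.\]
Let $\lambda\in R$ and $\rho\in\{\sigma,\tau\}$, and put $y=\sum_j\rho(\lambda_j)v_j$. For every $i$ we have
\[h_\rho(v_i,y)=\sum_j\lambda_jh_\rho(v_i,v_j)=\sum_j\lambda_jh_\rho(v_j,v_i)=h_\rho\Bigl(\sum_j\lambda_jv_j,v_i\Bigr)=0.\]
As $y$ is an $F$-linear combination of the $v_i$, we get $h_\rho(y,y)=0$, hence $y=0$. This shows that $R$ is invariant under the coordinatewise action of $\sigma$ and $\tau$, and therefore of $\Gal(F/\Q)$.

Suppose that $R\ne0$, and choose $\lambda\in R$ with one coordinate equal to $1$. The sum of its images under $\Gal(F/\Q)$ lies in $R\cap\Q^s$ and has a coordinate equal to $w$. This contradicts the independence of the $v_j$ over $\Q$. Hence the $v_j$ are linearly independent over $F$, and $s\le m$.
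\end{proof}

We can now determine the asymptotic behaviour of Wilson's function.

\begin{theorem}
\label{t:wilson}
For every $n\ge7$,
\[\frac{(n+1)^2}4-4\ \le\ f(n)\ \le\ \frac{n^2}4+2n\lceil\log_2n\rceil^2+5n.\]
The lower bound holds already for torsion-free groups of class two.
\end{theorem}
\begin{proof}
Let $G$ be a finitely generated nilpotent group whose abelian subgroups have torsion-free rank at most $n$. Passing to a subgroup of finite index, we may assume that $G$ is torsion-free. By the Mal'cev correspondence (see \cite[Chapter 6]{Seg83}), there is a nilpotent Lie algebra $L$ over $\Q$ of dimension $h(G)$ such that $G$ is a subgroup of $L$ under the Baker--Campbell--Hausdorff product, and every element of $L$ has a positive integer multiple in $G$. Hence an abelian subalgebra of dimension $s$ has a basis contained in $G$. On this subalgebra the product is just addition, so the basis generates a free abelian subgroup of $G$ of rank $s$, and $s\le n$. Theorem~\ref{t:structure}, applied to $L$ with $k=n$, gives the upper bound.

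For the lower bound choose $w\equiv2\pmod4$ with $w\ge6$ and $|w-(n+1)/2|\le2$. Then $m=n-w\ge1$. Let $b$ be as in Proposition~\ref{p:forms}; after multiplying it by a positive integer we may assume that it maps $\Z^{mw}\times\Z^{mw}$ into $\Z^w$. Let $G$ be the set $\Z^{mw}\times\Z^w$ with the product
\[(x,u)(y,v)=(x+y,\,u+v+b(x,y)).\]
This is a central extension of $\Z^w$ by $\Z^{mw}$, so it is a finitely generated torsion-free group of class at most two, and
\[h(G)=(m+1)w=(n+1-w)w\ge(n+1)^2/4-4.\]
The elements $(x,u)$ and $(y,v)$ commute if and only if $b(x,y)=0$. Thus the image in $\Z^{mw}$ of an abelian subgroup spans an isotropic subspace, and the subgroup has rank at most $m+w=n$.
\end{proof}

\section{On complex Lie algebras}
\label{s:lie}

All Lie algebras in this section are complex and finite-dimensional, and $\alpha(L)$ denotes the largest dimension of an abelian subalgebra of $L$. We need two known results. The first follows from Mal'cev's determination of $\alpha$ for the simple algebras, reproduced in \cite[Table 1]{BC12}: if $L$ is semisimple, then $\dim L\le7\alpha(L)$. The second is due to Buhler, Gupta and Harris \cite{BGH87}, see also \cite{MilA}: any $t\ge2$ alternating forms on $\CC^u$ have a common isotropic subspace of dimension $\lfloor(2u+t)/(t+2)\rfloor$, and for suitable forms there is no larger one.

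The following reduction is standard, cf.\ \cite{Mil06}.

\begin{lemma}
\label{l:lie}
If $\alpha(L)\le n$, then $L$ has a nilpotent subalgebra of codimension at most $8n$.
\end{lemma}
\begin{proof}
By Levi's theorem and the first result above, the soluble radical $R$ has codimension at most $7n$. Let $A$ be a maximal abelian ideal of $R$. By Lie's theorem, every non-zero ideal of $R/A$ contains a one-dimensional ideal of $R/A$, so $C_R(A)=A$ as in Lemma~\ref{l:count}. Also, $R$ acts on $A$ by triangular matrices in a suitable basis. The elements acting with zero diagonal form an ideal $N$ of $R$ which contains $A$ and has codimension at most $\dim A\le n$ in $R$. Since $N/A$ embeds into the strictly triangular matrices and $N$ acts nilpotently on $A$, the algebra $N$ is nilpotent.
\end{proof}

\begin{theorem}
\label{t:lie}
We have $l(n)=n^2/8+O(n\log^2n)$. The same formula holds if only soluble, or only nilpotent, complex Lie algebras are considered.
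\end{theorem}
\begin{proof}
Let $\alpha(L)\le n$. By Lemma~\ref{l:lie} and Theorem~\ref{t:structure}, there is a subalgebra $K$ of class at most two and codimension at most $8n+e(n)$. We may assume that $K\ne0$. Put $z=\dim Z(K)$ and $u=\dim K/Z(K)$, so that $1\le z\le n$. The bracket is given by $z$ alternating forms on $K/Z(K)$, and the preimage of a common isotropic subspace is abelian. Adding the zero form, so as to have at least two forms, we obtain
\[n-z\ge\left\lfloor\frac{2u+z+1}{z+3}\right\rfloor\ge\frac{2u-1}{z+3}.\]
Hence $2u\le(n+3)^2/4+1$ and $\dim K=u+z\le n^2/8+O(n)$. The upper bound follows.

The lower bound is known \cite{Mil06}, and we recall the argument. For $n\ge4$ put $t=\lfloor n/2\rfloor$, $s=n-t$ and $u=\lfloor st/2\rfloor$. Then $(2u+t)/(t+2)<s+1$. Thus $t$ suitable forms on $\CC^u$ define an algebra $L=\CC^u\oplus\CC^t$ of class at most two with $\alpha(L)\le s+t=n$ and $\dim L\ge n^2/8$.
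\end{proof}

\begin{remark}
By Theorem~\ref{t:lie}, the complexified Lie algebras of the groups constructed in Theorem~\ref{t:wilson} have abelian subalgebras of dimension at least $(\sqrt2-o(1))n$. More generally, an estimate for abelian subalgebras that remains valid over $\CC$ cannot give a lower bound for $f$ with leading coefficient greater than $1/8$.
\end{remark}

\section{Finite $p$-groups}
\label{s:finite}

For finite $p$-groups, Theorem~\ref{t:structure} improves the constant in the bound of Burnside and Miller from $\sqrt2$ to $2$.

\begin{theorem}
\label{t:finite}
Every group of order $p^N>1$ has an abelian normal subgroup of order $p^k$ with
\[k\ge2\sqrt N-4\lceil\log_2N\rceil^2-10.\]
\end{theorem}
\begin{proof}
Let $p^k$ be the largest order of an abelian normal subgroup, and put $c=2\lceil\log_2N\rceil^2+5$. Since $1\le k\le N$, Theorem~\ref{t:structure} gives $N\le k^2/4+ck\le(k/2+c)^2$.
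\end{proof}

Together with the examples of \cite{Ols78}, this places the best constant between $2$ and $\sqrt8$, both for abelian subgroups and for abelian normal subgroups.

In an individual group these two kinds of subgroups can have very different sizes. It is asked in \cite[Section 3]{HPPS23} whether the abelian subgroups of a finite $p$-group have order at most $p^{2k}$ whenever its abelian normal subgroups have order at most $p^k$. The same question is asked there for ranks, with bounds $2k$ and $k$. Our last result shows that no linear bound exists in either case. It uses \cite[Lemma 2]{Ols78}: if $2a<s(s-1)$, then there is an alternating bilinear map $\F_p^a\times\F_p^a\to\F_p^s$ with no isotropic subspace of dimension $s$.

\begin{proposition}
\label{p:nonnormal}
For every prime $p$ and every $s\ge3$ there is a finite $p$-group which has an elementary abelian subgroup of rank $\binom s2-1$, and in which every abelian normal subgroup has order less than $p^{2ps}$.
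\end{proposition}
\begin{proof}
Put $a=\binom s2-1$, $U=\F_p^a$ and $W=\F_p^s$. Let $\varphi\colon U\times U\to W$ be alternating with no isotropic subspace of dimension $s$, and choose a bilinear map $\psi$ with $\varphi(x,y)=\psi(x,y)-\psi(y,x)$. Index the coordinates of the direct powers $U^p$ and $W^p$ by $\Z/p\Z$, and let $P$ be the set $U^p\times W^p$ with the product
\[(x,u)(y,v)=\bigl(x+y,\ u+v+(\psi(x_i,y_{i+1}))_i\bigr).\]
The cyclic shift of coordinates is an automorphism $g$ of $P$ of order $p$; let $G=P\rtimes\langle g\rangle$. The elements $(x,0)$ with $x_i=0$ for all $i\ne0$ form an elementary abelian subgroup of rank $a$.

Let $A$ be an abelian normal subgroup of $G$, and let $V$ be the image of $A\cap P$ in $U^p$. Then $V$ is $g$-invariant, and $C_V(g)$ consists of constant tuples. Elements of $P$ lying over $(x,\dots,x)$ and $(y,\dots,y)$ commute only if $\varphi(x,y)=0$, so $\dim C_V(g)\le s-1$. Since $(g-1)^p=0$ on $V$, it follows that $\dim V\le p(s-1)$. Hence
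\[\log_p|A|\le1+p(s-1)+ps<2ps.\qedhere\]
\end{proof}

\end{document}
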